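\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\defi}[1]{{\upshape\sffamily #1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\la}{\lambda}
\newcommand{\oo}{\otimes}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Theorem on Equivariant $\D$-modules on Spherical Varieties}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
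\numberwithin{equation}{section}

\begin{document}

\title{Characters of equivariant $\D$-modules on spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the character, the Hodge filtration and the characteristic cycle of every simple equivariant $\D$-module on every smooth complex spherical variety. The characteristic cycle is always multiplicity-free. On an affine variety, the highest weights are the points of a lattice coset in a convex polyhedron, whose inequalities come from divisors in the conormal bundles of the orbits. In general there is one further condition for each simple root, and convexity can fail. The proofs use no classification. Raicu's formulas for general, symmetric and skew-symmetric matrices are special cases.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a connected reductive group over $\C$, acting with finitely many orbits on a smooth irreducible variety $X$. Each orbit $O$ and each irreducible equivariant local system $\mc{E}$ on $O$ determine a simple equivariant $\D$-module $\mc{L}(O,\mc{E})$, and there are no others. This classification says little about the sections of these modules. In particular it does not give their \defi{characters}, that is, the decompositions of their global sections into irreducible representations $V_\la$. Raicu \cite{Rai} found the characters for the spaces of general, symmetric and skew-symmetric matrices. These three spaces are \defi{spherical}: a Borel subgroup $B\subset G$ has a dense orbit. Here we solve the problem for all smooth spherical varieties. Besides \cite{Rai}, the closest earlier work is of two kinds.
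\begin{itemize}
\item {\bf Multiplicity one.} L\H{o}rincz and Walther \cite{LW} showed that simple equivariant $\D$-modules on spherical varieties have multiplicity-free global sections (for vector spaces see also \cite{Pet}). They proved in most cases that the characteristic cycle is multiplicity-free as well, and they described the categories of equivariant $\D$-modules on the irreducible spherical representations. Multiplicity one leaves the problem of deciding which $V_\la$ occur.
\item {\bf Localization at a semi-invariant.} Perlman and Raicu \cite{PR} computed Hodge filtrations for the generic determinant. For a semi-invariant $f$ on an affine spherical variety, L\H{o}rincz and Yang \cite{LY} expressed the weight and Hodge filtrations on localizations at $f$ through roots of $b$-functions. This gives the characters and Hodge filtrations of the composition factors of $(\mc{O}_X)_f\cdot f^{-\alpha}$ for determinants, Pfaffians and the Freudenthal cubic.
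\end{itemize}
We need no semi-invariant, and $X$ need not be a vector space or even affine. The general shape of the answer is as follows. Hodge filtrations are indexed so that $F_0$ is the first non-zero step.

\begin{theorem}\label{thm:basic}
Let $M$ be a simple equivariant $\D$-module on a smooth spherical variety $X$. The characteristic cycle of $M$ is multiplicity-free. If $X$ is affine, then
\[H^0(X,M)=\bigoplus_{\la\in\mc{P}}V_\la\qquad\text{and}\qquad H^0(X,F_pM)=\bigoplus_{\la\in\mc{P},\ h(\la)\leq p}V_\la,\]
where $\mc{P}$ is the intersection of a lattice coset with a convex polyhedron, and $h$ is a maximum of finitely many affine functions.
\end{theorem}

\subsection*{The character formula}

Eigenvectors and eigensections are always non-zero and taken with respect to $B$. Let $\mc{A}$ be a $B$-linearized line bundle on a smooth variety with a dense $B$-orbit. A \defi{fractional eigensection} of $\mc{A}$ of weight $\la$ is an $\ell$-th root of a rational eigensection of $\mc{A}^{\oo\ell}$ of weight $\ell\la$, for some $\ell>0$. If it exists, it is unique up to a scalar. Its order along a prime divisor is a rational number, and is an affine function of $\la$.

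For a $G$-orbit $Y\subset X$ we write $N_Y$ for the normal bundle, $T^*_YX$ for the conormal bundle, and $\Lambda_Y$ for the closure of $T^*_YX$ in $T^*X$. The variety $T^*_YX$ is again spherical \cite{Pan}. For each of its finitely many $B$-stable prime divisors $D$ we set
\begin{equation}\label{eq:aD}
a_D(\la)=\ord_D\bigl(\text{fractional eigensection of }\det N_Y\text{ of weight }\la\bigr),
\end{equation}
where $\det N_Y$ is pulled back to $T^*_YX$. We call $D$ a \defi{wall} if it is $G$-stable. If a wall $D\subset T^*_YX$ lies in $\Lambda_{Y'}$ for an orbit $Y'\neq Y$, we draw an \defi{arrow} $Y'\xrightarrow{D}Y$. These data depend only on $X$. The graph of arrows is the holonomy diagram of \cite{SKKO}.

Now let $M=\mc{L}(O,\mc{E})$. The local system $\mc{E}$ has rank one. Let $\Pi$ be the set of weights of rational eigensections of $\mc{E}\oo\det N_O$ on $T^*_OX$. It is a coset of the lattice $\Xi$ of weights of rational eigenfunctions on $T^*_OX$. For $\la\in\Pi$, let $d(\la)$ be the degree of the corresponding eigensection along the fibers of $T^*_OX\to O$.

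An arrow labeled $D$ is \defi{fractional} if $a_D$ is defined on $\Pi$ and its values there are not integers. We let $\mc{S}$ be the set of orbits reached from $O$ by a path of fractional arrows, the empty path included. We will see that all the functions $a_D$ used below are defined on $\Pi$ and are constant modulo $\Z$ there. Let $\mc{P}$ be the set of $\la\in\Pi$ such that, for every $Y\in\mc{S}$,
\begin{enumerate}
\item[(P1)] $a_D(\la)\notin\Z_{<0}$ for each $B$-stable prime divisor $D\subset T^*_YX$;
\item[(P2)] $a_D(\la)\notin\Z_{\geq 0}$ for each arrow $Y\xrightarrow{D}Y''$.
\end{enumerate}
Each of these conditions is either empty or a linear inequality. We define
\begin{equation}\label{eq:h}
h(\la)=d(\la)+\max\bigl(\lceil a_{D_1}(\la)\rceil+\cdots+\lceil a_{D_k}(\la)\rceil\bigr),
\end{equation}
the maximum being over all paths $O\xrightarrow{D_1}\cdots\xrightarrow{D_k}Y$ of fractional arrows, with $k\geq0$.

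One more ingredient is needed when $X$ is not affine. Let $X_O$ be the complement in $X$ of the $B$-stable prime divisors that do not contain $O$. The weights of the eigenvectors in $H^0(X_O,M)$ form the set
\[\Pi^+=\{\la\in\Pi: a_D(\la)\geq0\text{ for all $B$-stable prime divisors }D\subset T^*_OX\text{ dominating }O\}.\]
The common annihilator of these eigenvectors in $\C[X_O]$ defines the closure of a $B$-orbit $Q$ (Lemma~\ref{lem:Q}). For a simple root $\alpha$, let $P_\alpha\supset B$ be the corresponding minimal parabolic, and put $\la^\alpha=\la-(\langle\la,\alpha^\vee\rangle+1)\alpha$. For a $B$-stable prime divisor $E$ of the smooth variety $P_\alpha Q$, define $a_E$ as in \eqref{eq:aD}, using the line bundle $\det N_{P_\alpha Q}$ on $P_\alpha Q$. The last condition is:
\begin{enumerate}
\item[(P3)] for each simple root $\alpha$ with $\la^\alpha\in\Pi^+$, we have $a_E(\la)\in\Z_{\geq0}$ for all $B$-stable prime divisors $E\subset P_\alpha Q$.
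\end{enumerate}

\begin{mainthm}
Let $X$ be a smooth spherical variety and let $M=\mc{L}(O,\mc{E})$.
\begin{enumerate}
\item[(a)] The characteristic cycle of $M$ is $\sum_{Y\in\mc{S}}[\Lambda_Y]$.
\item[(b)] If $X$ is affine, then $H^0(X,M)=\bigoplus_{\la\in\mc{P}}V_\la$.
\item[(c)] For arbitrary $X$, $H^0(X,M)$ is the direct sum of the $V_\la$ over those $\la\in\mc{P}$ that satisfy \textup{(P3)}.
\item[(d)] A summand $V_\la\subset H^0(X,M)$ lies in $H^0(X,F_pM)$ if and only if $h(\la)\leq p$.
\end{enumerate}
\end{mainthm}

We call this the main theorem. It contains Theorem~\ref{thm:basic}.

\begin{example}\label{ex:quadric}
Let $\operatorname{SO}_n\times\C^*$ act on $\C^n$, with $n\geq5$. Let $q$ be the quadratic form and $x$ the linear eigenfunction. Take $O=\{q=0\}\setminus\{0\}$ and $\mc{E}$ trivial. Then $\Pi$ consists of the weights of the monomials $x^iq^k$, and (P1) for $O$ reads $i\geq0$, $k\leq-1$. The only arrow out of $O$ is $O\xrightarrow{D}\{0\}$, where $D$ is the dual quadric, and $a_D=-i-k-n/2$.

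If $n$ is even, the characteristic variety is irreducible, and (P2) adds the inequality $i+k+n/2\geq1$. If $n$ is odd, the characteristic variety has two components and there is no further inequality. In that case $h=-k-1+\max(0,\lceil-i-k-n/2\rceil)$.
\end{example}

\begin{remark}
The main theorem also computes $H^0(X,M\oo\mc{A})$ for every $G$-linearized line bundle $\mc{A}$. One applies it to the $\C^*$-bundle associated with $\mc{A}$, which is spherical for $G\times\C^*$. This covers, for instance, wonderful varieties and flag varieties with a spherical action of a reductive subgroup, with no positivity assumption on $\mc{A}$.
\end{remark}

\begin{remark}
Levasseur's conjecture \cite[Conjecture~5.17]{Lev}, which was one motivation for \cite{Rai}, concerns the existence of $[G,G]$-invariant sections. For affine $X$, part (b) shows that $M$ has such a section exactly when $\mc{P}$ contains a character of $G$.
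\end{remark}

\subsection*{Strategy for computing the characters}

The Fourier transform is central here, as it is in \cite{Rai}, but we apply it in the directions normal to each orbit $Y$. It turns $\Lambda_Y$ into a zero section and each wall into a hypersurface. By a theorem of Chen and Dirks \cite{CD}, it does not change $\gr^FM$. The structure of $\gr^FM$ in codimension one can therefore be read from rank one connections near a smooth divisor. Since $\gr^FM$ is Cohen--Macaulay, this is enough to construct its global sections, which settles the affine case.

In general we must also decide when an eigenvector defined on $X_O$ generates a finite dimensional representation. A Bernstein--Sato equation moves this question to the orbit $Q$, where it concerns a line bundle and the group $P_\alpha$.

\subsection*{Organization}

Section~\ref{sec:prelim} collects the background on spherical varieties, Hodge filtrations and the Fourier transform. In Section~\ref{sec:codim1} we describe $\gr^FM$ in codimension one and prove (a). Parts (b) and (d) are proved in Section~\ref{sec:affine}, and part (c) in Section~\ref{sec:general}. Section~\ref{sec:examples} treats spaces of matrices, and shows that (P3) cannot be omitted.

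\section{Preliminaries}\label{sec:prelim}

We fix $X$ and $M=\mc{L}(O,\mc{E})$ as in the main theorem. We write $B=TU$, with $T$ a maximal torus and $U$ unipotent, and $\mf{b}\subset\mf{g}$ for the Lie algebras of $B\subset G$. Equivariant $\D$-modules are strongly equivariant left modules \cite[Sections~11.5--11.6]{HTT}. Because $M$ is simple, every non-zero section of $M$ on an open set is non-zero at the generic point of $O$.

\subsection{Spherical varieties {\cite{BLV,Kno,Tim}}}

A spherical variety has finitely many $B$-orbits.

\begin{lemma}\label{lem:Borbit}
An irreducible equivariant connection on a $B$-orbit has rank one, and is generated by an eigensection. If a rank one connection on a $B$-orbit has a generator on which $\mf{b}$ acts by a character $\mu$ of $B$, then this generator can be identified with a fractional eigenfunction.
\end{lemma}

\begin{proof}
Subgroups of $B$ have abelian component groups, so the rank is one. The orbit is affine, so the Lie--Kolchin theorem gives an eigensection, which vanishes nowhere. In the second statement, $\mu$ vanishes on the Lie algebra of the stabilizer. Hence a multiple $\ell\mu$ is the weight of an eigenfunction $\phi$. Since $\mf{b}$ spans the tangent bundle, the connection is $\mc{O}\cdot\phi^{1/\ell}$.
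\end{proof}

In particular $\mc{E}$ has rank one, because it stays irreducible on the dense $B$-orbit of $O$.

Let $Y$ be a $G$-orbit, with dense $B$-orbit $Y^0$. Let $X_Y$ be the complement in $X$ of the $B$-stable prime divisors not containing $Y$. The set $X_Y$ is affine, it meets $Y$ in $Y^0$, and $GX_Y$ is the union of the orbits whose closure contains $Y$. If $Y\subset\ol{Y'}$ then $X_{Y'}\subset X_Y$.

Let $P=P_uL$ be the stabilizer of $X_Y$, with Levi subgroup $L\supset T$. The local structure theorem gives a closed $L$-stable subvariety $Z\subset X_Y$ such that $P_u\times Z\to X_Y$ is an isomorphism. Moreover $Z\cap Y=L/L_y$ is the unique closed $L$-orbit in $Z$, and $L_y\supset[L,L]$. By Luna's slice theorem, $Z\simeq L\times^{L_y}N$, where $N$ is the normal space to $Y$ at $y$. Extending central characters, we make $N$ a representation of $L=P/P_u$. We obtain $P$-equivariant identifications
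\begin{equation}\label{eq:chart}
X_Y=Y^0\times N,\qquad \hat{X}_Y:=T^*_YX|_{Y^0}=Y^0\times N^*.
\end{equation}
We record two consequences.
\begin{enumerate}
\item[(L1)] $\hat{X}_Y$ has a dense $B$-orbit. Indeed, the irreducible constituents of $\C[L\times^{L_y}N^*]$ are dual to those of $\C[Z]$, so they have multiplicity one. Also, $\hat{X}_Y$ is the product of a torus and an affine space. Its $B$-stable prime divisors are therefore cut out by eigenfunctions, and its units are eigenfunctions coming from $Y^0$.
\item[(L2)] Eigenvectors lift along surjections of $P$-equivariant modules over $\C[X_Y]$ or $\C[\hat{X}_Y]$. Indeed, for such modules, taking $P_u$-invariants is exact, and $L$ is reductive.
\end{enumerate}

\begin{lemma}\label{lem:L2}
Let $u$ be a fractional eigensection of a line bundle on a smooth spherical variety $V$. Assume that $u$ has order $>-1$ along the $G$-stable prime divisors, and order $\geq0$ along all other prime divisors. Then $|u|^2$ is locally integrable.
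\end{lemma}

\begin{proof}
Let $\partial$ be the sum of the $G$-stable prime divisors, and choose $0\leq c<1$ with $\operatorname{div}(u)\geq-c\,\partial$. Let $\pi:\tilde{V}\to V$ be an equivariant log resolution of $(V,\partial)$, and let $\tilde\partial$ be the sum of the $G$-stable prime divisors of $\tilde V$. By \cite[Proposition~4.1]{Bri} there is a canonical divisor $K_{\tilde V}=-\tilde\partial-\tilde{C}$, where $\tilde{C}$ is effective and has no $G$-stable component. Then $K_V=-\partial-\pi_*\tilde C$, and
\[K_{\tilde V/V}-\pi^*\partial=-\tilde\partial+(\pi^*\pi_*\tilde C-\tilde C)\geq-\tilde\partial.\]
Since $K_{\tilde V/V}\geq0$, we get $K_{\tilde V/V}-c\,\pi^*\partial\geq-c\,\tilde\partial$. All coefficients are thus $>-1$, which gives integrability.
\end{proof}

\subsection{Hodge filtrations {\cite{Sai1,Sai2}}}

Let $W$ be a smooth variety. Let $\mc{N}$ be the minimal extension to $W$ of a rank one regular connection $\mc{K}$ with finite monodromy on a smooth irreducible locally closed subvariety. Then $\mc{N}$ is a direct summand of the filtered $\D$-module underlying a pure Hodge module, namely the sum of its Galois conjugates.

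The resulting Hodge filtration is determined by its restriction to a dense open subset of the support \cite[Section~3.2]{Sai1}, where it is induced by a one-step filtration of $\mc{K}$. It is therefore unique up to a shift, and it is preserved by any group for which $\mc{N}$ is equivariant. We view $\gr^F\mc{N}$ as a sheaf on $T^*W$, and use the following facts.
\begin{enumerate}
\item[(H1)] $\gr^F\mc{N}$ is Cohen--Macaulay \cite[Lemme~5.1.13]{Sai1}. So it has no embedded points, and a rational section that is regular in codimension one on its support is regular.
\item[(H2)] If $\mc{K}$ is defined on a smooth closed subvariety $W'$, then $\gr^F\mc{N}$ is the line bundle $\mc{K}\oo\det N_{W'}$ on $T^*_{W'}W$, graded by degree along the fibers.
\item[(H3)] Suppose that $\{g=0\}$ is a smooth divisor, and that $\mc{N}$ is generated by $u=\psi g^c$, with $-1<c<0$ and $\psi$ a root of a unit. Then $F_p\mc{N}=\mc{O}_W\cdot g^{-p}u$. Hence $\gr^F\mc{N}$ is free of rank one, on the symbol of $u$, over the reduced union of the zero section and the conormal bundle of the divisor.
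\item[(H4)] If $\Supp\mc{N}=W$, then $F_0\mc{N}$ consists of the rational sections $u$ of $\mc{K}$ for which $|u|^2$ is locally integrable \cite{Sai2}.
\end{enumerate}

We also use the standard truncated form of algebraic microlocalization (compare \cite{Gin}). Consider the Rees module $\bigoplus_pF_pM\cdot\hbar^p$ over the Rees algebra of $\D_X$. Modulo $\hbar^\ell$, commutation with any operator is nilpotent, so we may localize at arbitrary symbols. This gives $G$-equivariant sheaves $\mc{R}_\ell$ on $T^*X$, with $\mc{R}_1=\gr^FM$. Multiplication by $\hbar$ gives injections $\mc{R}_\ell\to\mc{R}_{\ell+1}$, and there are exact sequences
\begin{equation}\label{eq:Rees}
0\longrightarrow\gr^FM\xrightarrow{\ \hbar^\ell\ }\mc{R}_{\ell+1}\longrightarrow\mc{R}_\ell\longrightarrow0.
\end{equation}

\subsection{The Fourier transform normal to an orbit}

Let $Y\subset\ol{O}$ be an orbit, and take dual coordinates $z_i$ on $N$ and $w_i$ on $N^*$ in \eqref{eq:chart}. Setting $w_i=-\partial_{z_i}$ and $\partial_{w_i}=z_i$ identifies $\D(X_Y)$ with $\D(\hat{X}_Y)$, and $T^*X_Y$ with $T^*\hat{X}_Y$. The zero section of $T^*\hat{X}_Y$ corresponds to $\Lambda_Y\cap T^*X_Y$.

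Let $\hat{M}_Y$ be the space $M(X_Y)$, regarded as a $\D$-module on $\hat{X}_Y$. It is simple, and it is $B$-equivariant once the action is twisted by $\det N^*$. We always measure weights in $M$. So a fractional eigenfunction $u\in\hat{M}_Y$ has weight $\wt(u)+\wt(\det N)$, and is a fractional eigensection of $\det N_Y$.

For $Y=O$ we have
\begin{equation}\label{eq:MXO}
M(X_O)=H^0(\hat{X}_O,\mc{E}\oo\det N_O).
\end{equation}
The eigenvectors in this space have weights in $\Pi^+$, each occurring once. Since $M(X_Y)$ and $H^0(X,M)$ embed in $M(X_O)$, their eigenvectors are also determined up to scalars by their weights.

By Lemma~\ref{lem:Borbit}, $\hat{M}_Y$ is the minimal extension of a rank one connection with finite monodromy on a $B$-orbit. It therefore has a Hodge filtration of its own.

\begin{lemma}\label{lem:Fourier}
There is an isomorphism $\gr^F\hat{M}_Y\simeq\gr^FM|_{T^*X_Y}$ of ungraded sheaves, compatible with weights. It identifies the two symbols of any eigenvector of $M(X_Y)$.
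\end{lemma}

\begin{proof}
The operator $\sum_i\partial_{z_i}z_i$ commutes with $B$, so it acts on each eigenvector by a scalar. An eigenvector generates $M(X_Y)$. Hence $M(X_Y)$ is the direct sum of the eigenspaces $M^\chi$ of this operator, that is, it is monodromic.

By \cite[Theorems~1.4 and~1.5]{CD}, the Hodge filtration of a monodromic mixed Hodge module respects this decomposition. Moreover, the Fourier transform lifts to a functor on such Hodge modules, and the Hodge filtration of the transform is $\hat{F}_pM^\chi=F_{p-\lceil\chi\rceil}M^\chi$.

Thus $(\hat{M}_Y,\hat F)$ is a filtered direct summand of a mixed Hodge module. Being simple, it is a summand of a pure weight graded piece. So $\hat F$ is its Hodge filtration up to a shift. On each $M^\chi$ the filtrations $F$ and $\hat F$ differ only by a shift, so the identity maps of the $M^\chi$ induce the required isomorphism.
\end{proof}

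\section{The characteristic variety in codimension one}\label{sec:codim1}

Put $\mc{G}=\gr^FM$. Its support is a union of conormal varieties of orbits. We let $\mc{S}(M)$ be the set of orbits $Y$ with $\Lambda_Y\subset\Supp\mc{G}$. By Lemma~\ref{lem:Fourier}, $Y\in\mc{S}(M)$ exactly when $\hat{M}_Y$ has full support.

The second assertion of the next lemma is a form of the principle that microlocal symbols are half-densities \cite{SKKO}.

\begin{lemma}\label{lem:generic}
Let $Y\in\mc{S}(M)$, and let $\Omega$ be the dense $G$-orbit of $\Lambda_Y$. Near $\Omega$, the sheaf $\mc{G}$ is a line bundle on the reduced variety $\Omega$. For some $\ell>0$ there is an equivariant isomorphism $\mc{G}^{\oo\ell}\simeq(\det N_Y)^{\oo\ell}$ on $\Omega$.
\end{lemma}

\begin{proof}
The module $\hat{M}_Y$ is generically a connection of rank one. The first assertion follows from Lemma~\ref{lem:Fourier} and $G$-equivariance.

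For the second, fix $p\in\Omega$. It suffices to show that each $\xi$ in the Lie algebra of the stabilizer of $p$ acts by the same scalar on the fibers of $\mc{G}$ and $\det N_Y$. Choose local coordinates $(y,z)$ at the base point $x$ of $p$, with $Y=\{z=0\}$. The vector field of $\xi$ is tangent to $Y$, so it has the form
\[\xi=\sum_ib_i\partial_{y_i}+\sum_{j,k}c_{jk}z_k\partial_{z_j}.\]
With $\theta_k=\sum_jc_{jk}\partial_{z_j}$, this gives
\[\hbar\xi=\sum_ib_i\cdot(\hbar\partial_{y_i})+\sum_k(\hbar\theta_k)\cdot z_k-\hbar\sum_jc_{jj}.\]
The symbols of $\partial_{y_i}$ and $z_k$ annihilate $\mc{G}$ near $p$. So $\hbar\partial_{y_i}$ and $z_k$ map $\mc{R}_2$ into $\hbar\mc{R}_2\simeq\mc{G}$ there. Since $\xi$ fixes $p$, the symbols of $b_i$ and $\theta_k$ vanish at $p$. Therefore $\xi$ acts on the fiber of $\mc{G}$ at $p$ by $-\sum_jc_{jj}(x)$, which is its trace on the normal space.
\end{proof}

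For $Y\in\mc{S}(M)$, let $\Pi_Y$ be the set of weights of rational eigensections of $\mc{G}$ on $\Lambda_Y$. We denote by $\sigma_{Y,\la}$ the eigensection of weight $\la\in\Pi_Y$. It is unique up to a scalar, so it is homogeneous for the grading of $\gr^FM$. We write $h_Y(\la)$ for its degree. By (H2), $\Pi_O=\Pi$ and $h_O=d$.

Under Lemma~\ref{lem:Fourier}, $\sigma_{Y,\la}$ corresponds to a rational eigensection $u_\la$ of $\hat{M}_Y$. This is a fractional eigenfunction on $\hat{X}_Y$, and its order along a divisor $D$ is $a_D(\la)$. A $B$-stable prime divisor $D\subset T^*_YX$ that is not a wall meets $\Omega$. Lemma~\ref{lem:generic} therefore gives
\begin{equation}\label{eq:colors}
\ord_D\sigma_{Y,\la}=a_D(\la)\in\Z\qquad\text{if $D$ is not a wall.}
\end{equation}

\begin{lemma}\label{lem:arrow}
Let $Y'\xrightarrow{D}Y$ be an arrow, and write $H=D\cap\hat{X}_Y=\{g=0\}$. Then $\Lambda_{Y'}\cap T^*X_Y$ is the conormal variety of $H$ in $T^*\hat{X}_Y$. In particular, $D$ determines $Y'$.

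Write the covectors conormal to $H$ as $\tau\,dg$. The rational eigenfunctions on $\Lambda_{Y'}$ are the products $\phi\tau^k$, where $k\in\Z$ and $\phi$ is a rational eigenfunction on $\hat{X}_Y$ of order zero along $H$.
\end{lemma}

\begin{proof}
The dilations of $N$ commute with $B$, so they preserve each of the finitely many $B$-orbits in $X_Y$. The irreducible Lagrangian $\Lambda_{Y'}\cap T^*X_Y$ is thus conic also in $T^*\hat{X}_Y$. It is therefore the conormal variety of its intersection with the zero section. That intersection is irreducible, contains $H$, and is not all of $\hat{X}_Y$. So it equals $H$.

A rational eigenfunction on this conormal variety is homogeneous in $\tau$, so it is $\tau^k$ times a rational eigenfunction on $H$. The latter is a ratio of regular eigenfunctions, and these lift to $\hat{X}_Y$ by (L2).
\end{proof}

\begin{proposition}\label{prop:walls}
Let $D\subset T^*_YX$ be a wall contained in $\Supp\mc{G}$. Exactly one of the following holds.
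\begin{enumerate}
\item The only component of $\Supp\mc{G}$ containing $D$ is $\Lambda_Y$. In this case $\ord_D\sigma_{Y,\la}=a_D(\la)$ for $\la\in\Pi_Y$.
\item The only component containing $D$ is $\Lambda_{Y'}$, where $Y'\xrightarrow{D}Y$. In this case $\ord_D\sigma_{Y',\la}=-1-a_D(\la)$ for $\la\in\Pi_{Y'}$.
\item The components containing $D$ are $\Lambda_Y$ and $\Lambda_{Y'}$, where $Y'\xrightarrow{D}Y$. In this case $\Pi_Y=\Pi_{Y'}$, the values of $a_D$ on this set are not integers, and
\[h_Y(\la)-h_{Y'}(\la)=\lceil a_D(\la)\rceil.\]
If this number is negative, then $\sigma_{Y',\la}$, extended by zero on $\Lambda_Y$, is regular at the generic point of $D$.
\end{enumerate}
In cases \textup{(1)} and \textup{(2)}, $\mc{G}$ is a line bundle on a smooth variety at the generic point of $D$. So the orders are defined, and they are integers.
\end{proposition}

\begin{proof}
Let $H=D\cap\hat{X}_Y=\{g=0\}$. The support of $\hat{M}_Y$ is irreducible and contains $H$, so it is either $H$ or $\hat{X}_Y$. We work near the generic point of $H$, and use Lemmas~\ref{lem:Fourier} and~\ref{lem:arrow}.

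Suppose that the support is $H$. By (H2), $\mc{G}$ is a line bundle on the conormal variety of $H$, which must be some $\Lambda_{Y'}$. Its eigensections are $\psi\tau^k[1/g]$, where $[1/g]$ is the generator of $N_H$ dual to $dg$, and $\psi$ is a fractional eigenfunction of order zero along $H$. Such a section has order $k$ along $D$. It has the same weight $\la$ as $\psi g^{-k-1}$, so $a_D(\la)=-k-1$. This is case (2).

Suppose that the support is $\hat{X}_Y$. Choose $\mu\in\Pi_Y$ with $-1<a_D(\mu)\leq0$. For $\la\in\Pi_Y$ we have $u_\la=\phi g^ku_\mu$, where $k=\lceil a_D(\la)\rceil$ and $\phi$ has order zero along $H$. If $a_D(\mu)=0$, then locally $\hat{M}_Y=\mc{O}\cdot u_\mu$, and we are in case (1).

If $a_D(\mu)<0$, then (H3) applies. The conormal variety of $H$ is then a second component $\Lambda_{Y'}$, and $\mc{G}$ is free of rank one over $\Lambda_Y\cup\Lambda_{Y'}$, on the symbol $e$ of $u_\mu$. The eigensections on the two components are
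\[\sigma_{Y,\la}=\phi g^ke,\qquad\sigma_{Y',\la}=\phi\tau^{-k}e,\]
so $\Pi_Y=\Pi_{Y'}$. The functions $g$ and $\tau$ are conjugate variables, and the symplectic form has degree one for the scaling of $T^*X$. Hence $\deg g+\deg\tau=1$, and $h_Y(\la)-h_{Y'}(\la)=k$.

Finally, $\tau$ extends locally to the symbol of a vector field on $\hat{X}_Y$, which vanishes on $\Lambda_Y$. For $k<0$ the section $\phi\tau^{-k}e$ is therefore regular, and zero on $\Lambda_Y$.
\end{proof}

\begin{theorem}\label{thm:CC}
We have $\mc{S}(M)=\mc{S}$, and $\Pi_Y=\Pi$ for every $Y\in\mc{S}$. Moreover $h=\max_{Y\in\mc{S}}h_Y$. Part \textup{(a)} of the main theorem holds.
\end{theorem}

\begin{proof}
Let $Y'\xrightarrow{D}Y$ be an arrow with $Y'\in\mc{S}(M)$ and $\Pi_{Y'}=\Pi$. We are in case (2) or (3) of Proposition~\ref{prop:walls}, so $a_D$ is defined on $\Pi$. If the arrow is fractional we are in case (3), so $Y\in\mc{S}(M)$ and $\Pi_Y=\Pi$. Starting from $O$, we find that $\mc{S}\subset\mc{S}(M)$, and that $\Pi_Y=\Pi$ for $Y\in\mc{S}$.

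Conversely, let $Y\in\mc{S}(M)$ with $Y\neq O$. Suppose that $u_\la$ has integer order along every divisor of $\hat{X}_Y$. By (L1), we may then choose $\la\in\Pi_Y$ so that $u_\la$ is a root of a unit on $Y^0$. The simple modules $\hat{M}_Y$ and $\mc{O}\cdot u_\la$ agree generically, so they are equal. This means that $M|_{X_Y}$ is supported on $Y^0$, which is false.

So some $a_D$ takes non-integer values on $\Pi_Y$. By \eqref{eq:colors}, $D$ is a wall, and it must be in case (3). We obtain an arrow $Y'\xrightarrow{D}Y$ with $Y'\in\mc{S}(M)$ and $\dim Y'>\dim Y$. By descending induction on dimension, $Y'\in\mc{S}$, and therefore $Y\in\mc{S}$.

Summing the formula of case (3) along a path shows that the term of \eqref{eq:h} given by a path ending at $Y$ is $h_Y$. The multiplicities in the characteristic cycle are equal to one by Lemma~\ref{lem:generic}.
\end{proof}

For $Y\in\mc{S}$, let $\Lambda_Y^\circ$ be the complement in $\Lambda_Y$ of the other components of $\Supp\mc{G}$. A $B$-stable prime divisor of $\Lambda_Y$ either meets $T^*_YX$ or is a component of $\Lambda_Y\setminus T^*_YX$. In the second case it is $G$-stable. It is then the closure of the wall of an arrow out of $Y$, because the union of the conormal bundles of the orbits is closed in $T^*X$. The poles of an eigensection are $B$-stable. So \eqref{eq:colors} and Proposition~\ref{prop:walls} give
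\begin{equation}\label{eq:Pmeaning}
\mc{P}=\{\la\in\Pi:\ \sigma_{Y,\la}\text{ is regular in codimension one on }\Lambda_Y^\circ\text{ for all }Y\in\mc{S}\}.
\end{equation}

\section{Equivariant $\D$-modules on affine spherical varieties}\label{sec:affine}

The two propositions of this section hold for every smooth spherical $X$.

\begin{proposition}\label{prop:necessary}
If $V_\la$ occurs in $H^0(X,M)$, then $\la\in\mc{P}$.
\end{proposition}

\begin{proof}
Fix $Y\in\mc{S}$. For a section $v$ of $F_pM$, let $v_\ell$ be the image of $\hbar^pv$ in $\mc{R}_\ell$. Consider the sections $v\in M(X_Y)$ such that every $v_\ell$ vanishes at the generic point of $\Lambda_Y$. This condition does not depend on $p$, and it defines a $\D$-submodule. The submodule is proper because $\Lambda_Y\subset\Supp\mc{G}$, so it is zero.

Now let $v\in H^0(X,M)$ be an eigenvector of weight $\la$. By the previous paragraph there is a least $\ell$ for which $v_\ell$ is non-zero on $\Lambda_Y^\circ$. By \eqref{eq:Rees}, $v_\ell$ defines an eigensection of $\mc{G}$ on $\Lambda_Y^\circ$ of weight $\la$. By (H1) it is generically non-zero. Thus $\la\in\Pi$ and $\sigma_{Y,\la}$ is regular on $\Lambda_Y^\circ$. We conclude by \eqref{eq:Pmeaning}.
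\end{proof}

\begin{proposition}\label{prop:sufficient}
Let $\la\in\mc{P}$, let $p=h(\la)$, and let $\mc{S}_\la=\{Y\in\mc{S}:h_Y(\la)=p\}$.
\begin{enumerate}
\item[(i)] For $Y\in\mc{S}_\la$ there is an eigenvector $v_Y\in F_pM(X_Y)$ of weight $\la$ whose symbol in $\gr^F_pM$ is generically non-zero on $\Lambda_Y$.
\item[(ii)] The sheaf $\gr^F_pM$ has a global eigensection of weight $\la$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $D\subset T^*_YX$ be a $B$-stable prime divisor. If $a_D(\la)$ is an integer, it is non-negative by (P1). Otherwise $D$ is a wall in case (3) of Proposition~\ref{prop:walls}. Then $\lceil a_D(\la)\rceil=h_Y(\la)-h_{Y'}(\la)\geq0$, by the maximality of $h_Y(\la)$, so $a_D(\la)>-1$.

By Lemma~\ref{lem:L2} and (H4), $u_\la$ is a global section of $F_0\hat{M}_Y$. Let $v_Y$ be the same element, viewed in $M(X_Y)$. By Lemma~\ref{lem:Fourier}, its symbol restricts to $\sigma_{Y,\la}$ on $\Lambda_Y$. The symbol therefore has degree $p$.

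(ii) Scale the $v_Y$ so that they all have the same restriction to $X_O$. Then $v_Y|_{X_{Y'}}=v_{Y'}$ whenever $Y,Y'\in\mc{S}_\la$ and $Y\subset\ol{Y'}$. Define a rational section $\sigma$ of $\mc{G}$ as follows. On $\Lambda_Y$ with $Y\in\mc{S}_\la$ it is the symbol of $v_Y$, and on the other components it is zero. It is an eigensection of weight $\la$ and degree $p$. By (H1), it suffices to check that $\sigma$ is regular in codimension one.

By \eqref{eq:Pmeaning}, we need only consider the wall of an arrow $Y'\xrightarrow{D}Y$ in case (3). There is nothing to check if neither orbit is in $\mc{S}_\la$. If $Y'\in\mc{S}_\la$ and $Y\notin\mc{S}_\la$, then $h_Y(\la)<h_{Y'}(\la)$, and regularity is part of Proposition~\ref{prop:walls}.

Suppose finally that $Y\in\mc{S}_\la$. The symbol of $v_Y$ is regular on $T^*X_Y$, which contains the generic point of $D$. So it is enough to see that this symbol agrees with $\sigma$ on $\Lambda_{Y'}$. If $Y'\in\mc{S}_\la$, this follows from $v_Y|_{X_{Y'}}=v_{Y'}$. If $Y'\notin\mc{S}_\la$, the symbol vanishes generically on $\Lambda_{Y'}$, because it has weight $\la$ and degree $p\neq h_{Y'}(\la)$.
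\end{proof}

\begin{proof}[Proof of parts \textup{(b)} and \textup{(d)} of the main theorem]
The representation $H^0(X,M)$ is multiplicity-free by \eqref{eq:MXO}, and its highest weights lie in $\mc{P}$ by Proposition~\ref{prop:necessary}. If $X$ is affine, then $H^0(X,\gr^F_pM)$ is a subquotient of $H^0(X,M)$. Proposition~\ref{prop:sufficient}(ii) then shows that every $\la\in\mc{P}$ occurs. This proves (b).

Now let $X$ be arbitrary, and let $v\in H^0(X,M)$ be an eigenvector of weight $\la$. Let $p$ be minimal with $v\in H^0(X,F_pM)$. By (H1), the symbol of $v$ is generically non-zero on some $\Lambda_Y$, so $p=h_Y(\la)\leq h(\la)$. On the other hand, for $Y\in\mc{S}_\la$ the restriction $v|_{X_Y}$ is a non-zero multiple of $v_Y$, so $p\geq h(\la)$. This proves (d).
\end{proof}

\section{Equivariant $\D$-modules on arbitrary spherical varieties}\label{sec:general}

Every $\la\in\mc{P}$ lies in $\Pi^+$. It is also dominant, since by (P1) it is the weight of a regular eigensection on $T^*_OX$. Let $v_\la\in M(X_O)$ be the eigenvector of weight $\la$. For a simple root $\alpha$, let $e_\alpha,f_\alpha\in\mf{g}$ be root vectors of weights $\alpha,-\alpha$.

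\begin{lemma}\label{lem:finite}
For $\la\in\mc{P}$, the representation $V_\la$ occurs in $H^0(X,M)$ if and only if $f_\alpha^{\langle\la,\alpha^\vee\rangle+1}v_\la=0$ for every simple root $\alpha$ with $\la^\alpha\in\Pi^+$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Assume that it holds. For any simple root $\alpha$, the vector $f_\alpha^{\langle\la,\alpha^\vee\rangle+1}v_\la$ is $U$-invariant of weight $\la^\alpha$, so it also vanishes when $\la^\alpha\notin\Pi^+$. Hence $v_\la$ generates a copy of $V_\la$ under $\mf{g}$.

Let $Y\subset\ol{O}$ be an orbit. The conditions (P1) and (P2) for the open set $GX_Y$ are among those for $X$. So Proposition~\ref{prop:sufficient}(ii) applies to $GX_Y$. It gives an eigensection of $\gr^FM$ of weight $\la$ on $X_Y$, which lifts by (L2) to an eigenvector in $M(X_Y)$. Thus $v_\la$ extends to each $X_Y$. These extensions glue to a section on $X'=\bigcup_YX_Y$, the union being over all orbits.

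We now have a $\mf{g}$-invariant section $\varphi$ of $V_\la^*\oo M$ on $X'$. On the open set of pairs $(\gamma,x)\in G\times X'$ with $\gamma x\in X'$, consider $\gamma^{-1}\varphi(\gamma x)-\varphi(x)$. It has zero derivative along the connected group $G$, and it vanishes for $\gamma=1$. So it is zero. The translates of $\varphi$ therefore glue to an invariant section on $GX'=X$.
\end{proof}

\subsection{The orbit $Q$}

We use the chart \eqref{eq:chart} for $Y=O$, and write $\D=\D(X_O)=\D(\hat{X}_O)$. Let $g_1,\dots,g_r$ be equations for the $B$-stable prime divisors of $\hat{X}_O$. Let $g_{r+1},\dots,g_q$ be a basis of its units modulo constants. By (L1), the weights of $g_1,\dots,g_q$ form a basis of $\Xi$.

For $s=(s_1,\dots,s_q)$ we write $g^s=\prod_ig_i^{s_i}$. By \eqref{eq:MXO}, the eigenvector of weight $\la\in\Pi^+$ is $g^{s(\la)}$, where $s(\la)\in\Z_{\geq0}^r\times\Q^{q-r}$.

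Now regard the $s_i$ as variables, let $K=\C(s)$, and consider the $\D\oo K$-module
\[\mc{V}=K[\hat{X}_O][(g_1\cdots g_r)^{-1}]\cdot g^s.\]
By the theorem of Sabbah and Gyoja \cite{Sab,Gyo}, there is a relation
\begin{equation}\label{eq:BS}
b(s)\,g^s\in\D[s]\cdot g_1\cdots g_r\,g^s,
\end{equation}
in which $b$ is a product of factors $n_1s_1+\cdots+n_rs_r+c$ with $n_i\in\Z_{\geq0}$ and $c\in\Q_{>0}$. The exponents of the units play no role, since they can be absorbed by an automorphism of $\D[s]$. In particular, $b(s(\la))\neq0$ for all $\la\in\Pi^+$.

\begin{lemma}\label{lem:Q}
The annihilator $I$ of $g^s$ in $\C[X_O]$ is the ideal of the closure of a $B$-orbit $Q$. It is also the common annihilator of the eigenvectors of $M(X_O)$. Near $Q$, the sections of $\D[s]g^s$ killed by $I$ form the free rank one module $\mc{O}_Q[s]\cdot g^s$.
\end{lemma}

\begin{proof}
As a $\mf{b}$-module, $\mc{V}$ is a rational representation twisted by a character. So every non-zero $\mf{b}$-stable $K$-subspace of $\mc{V}$ contains an eigenvector, that is, some $g^{s+k}$ with $k\in\Z^q$. By \eqref{eq:BS}, each $g^{s+k}$ generates $\mc{V}$. Hence $\mc{V}$ is simple.

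Let $J$ be an associated prime of the $\C[X_O]$-module $\mc{V}$. The $J$-power torsion in $\mc{V}$ is a non-zero submodule, so it is all of $\mc{V}$. Thus $J$ is the only associated prime, and $J=\sqrt{I}$. Since $I$ is $B$-stable, $J$ is the ideal of the closure of a $B$-orbit $Q$.

The elements of $\mc{V}$ killed by $J$ form a non-zero $\mf{b}$-stable subspace, which contains some $g^{s+k}$. Substituting $s-k$ for $s$ gives $Jg^s=0$, so $I=J$. The same substitution shows that $I$ kills every $g^{s+k}$. The second assertion holds because $\Z_{\geq0}^r$ is Zariski dense in $\C^r$, and $\C[X_O]$ commutes with all powers of the units.

Take local coordinates $(y,z)$ with $Q=\{z=0\}$. A vector field tangent to $Q$ is an $\mc{O}$-linear combination of fields from $\mf{b}$ and fields of the form $z_j\theta$. The former act on $g^s$ by elements of $\C[s]$, while $z_j\theta g^s=-\theta(z_j)g^s$. So $\mc{O}_Q[s]g^s$ is stable under all vector fields tangent to $Q$.

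After tensoring with $K$, this is a non-zero cyclic module with a connection, so it is free of rank one. As in Kashiwara's equivalence, we get $\D[s]g^s=\bigoplus_\nu\partial_z^\nu\,\mc{O}_Q[s]g^s$ locally. The part killed by $I$ is the summand with $\nu=0$.
\end{proof}

\begin{lemma}\label{lem:beta}
For $k\in\Z^q$ we have $g^{s+k}=\beta_k(s)\phi_k\,g^s$ near $Q$, where $\beta_k\in K^\times$ and $\phi_k$ is an eigenfunction on $Q$. If $\la,\mu\in\Pi^+$ and $k=s(\mu)-s(\la)$, then $\beta_k$ is regular and non-zero at $s(\la)$.
\end{lemma}

\begin{proof}
Let $\epsilon_i$ be the $i$-th unit vector. The element $g^{s+\epsilon_i}=g_ig^s$ lies in $\D[s]g^s$ and is killed by $I$. By Lemma~\ref{lem:Q} it is the product of $g^s$ with an element of $\C[Q][s]$. That element is an eigenvector, so it equals $\beta_{\epsilon_i}(s)\phi_{\epsilon_i}$ for a non-zero polynomial $\beta_{\epsilon_i}$. Shifting $s$ and iterating gives the first assertion.

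By \eqref{eq:BS}, near $Q$ we have
\[b(s)g^s\in\D[s]g^{s+\epsilon_i}\subset\beta_{\epsilon_i}(s)\,\D[s]g^s.\]
So $\beta_{\epsilon_i}$ divides $b$, and it has no zero on $s(\Pi^+)$. Any two points of $s(\Pi^+)$ can be joined inside $s(\Pi^+)$ by steps $\pm\epsilon_i$. The second assertion follows.
\end{proof}

\subsection{Reduction to a minimal parabolic}

\begin{proposition}\label{prop:rankone}
Let $\la\in\Pi^+$ be dominant, let $\alpha$ be a simple root with $\la^\alpha\in\Pi^+$, and put $m=\langle\la,\alpha^\vee\rangle$. Then $Q$ is open in $P_\alpha Q$, and $a_E(\la)$ is defined for every $B$-stable prime divisor $E\subset P_\alpha Q$. We have $f_\alpha^{m+1}v_\la=0$ if and only if all the $a_E(\la)$ are non-negative integers.
\end{proposition}

\begin{proof}
The weights in $\Pi^+$ are dominant for $L$, while $\langle\la^\alpha,\alpha^\vee\rangle<0$. So $\alpha$ is a root of $P_u$. Let $R$ be the unipotent radical of $P_\alpha$. The homomorphism $P_u\to U/R\simeq\C$ defines a function $t$ of weight $-\alpha$ on $O^0=P_u\times(Z\cap O)$. It is $R$-invariant, and $e_\alpha t$ is a non-zero constant. The $R$-invariants of $\C[\hat{X}_O][(g_1\cdots g_r)^{-1}]$ therefore have the basis $t^ig^k$, with $i\geq0$ and $k\in\Z^q$.

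The element $f_\alpha$ normalizes the Lie algebra of $R$. For $l\geq0$, the vector $f_\alpha^lg^s$ is thus $R$-invariant, and it is killed by $e_\alpha^{l+1}$. Comparing weights, we obtain
\begin{equation}\label{eq:expansion}
f_\alpha^lg^s=\sum_{0\leq j\leq l,\ j\alpha\in\Xi}p_{l,j}(s)\,t^{l-j}g^{s+k(j)},
\end{equation}
where $p_{l,j}\in\C[s]$ and $g^{k(j)}$ has weight $-j\alpha$. Specializing $s$ gives
\begin{equation}\label{eq:criterion}
f_\alpha^{m+1}v_\la=0\iff p_{m+1,j}(s(\la))=0\text{ for all }j.
\end{equation}

By \eqref{eq:expansion} with $l=1$, the ideal $I$ kills $f_\alpha g^s$. So $f_\alpha(I)\subset I$, which means that $f_\alpha$ is tangent to $Q$. Hence $Q$ is open in $P_\alpha Q$.

Next we specialize $\mc{O}_Q[s]g^s$ at $s(\la)$. By Kashiwara's equivalence, the result is the tensor product of $\det N_Q$ with a rank one connection. Its generator $w$ has weight $\la$. By Lemma~\ref{lem:Borbit}, $w$ is a fractional eigensection of $\det N_Q$, on which $f_\alpha$ acts through the $P_\alpha$-linearization of $\det N_{P_\alpha Q}$. In particular $a_E(\la)=\ord_Ew$ is defined.

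For the indices $j$ in \eqref{eq:criterion}, the weight $\la-j\alpha\in\Pi$ lies on the segment from $\la$ to $\la^\alpha$. It is therefore in $\Pi^+$. By Lemma~\ref{lem:beta}, equation \eqref{eq:expansion} specializes on $Q$ to
\[f_\alpha^{m+1}w=\Bigl(\sum_jp_{m+1,j}(s(\la))\,\beta_{k(j)}(s(\la))\,t^{m+1-j}\phi_{k(j)}\Bigr)w,\]
with every $\beta_{k(j)}(s(\la))$ non-zero. The powers of $t$ are linearly independent over $\C[Q]^U$. Comparing with \eqref{eq:criterion}, we conclude that
\[f_\alpha^{m+1}v_\la=0\iff f_\alpha^{m+1}w=0.\]

Suppose that $a_E(\la)\notin\Z_{\geq0}$ for some $E$. The vector field $f_\alpha$ is transverse to $E$, since together with $\mf{b}$ it spans the tangent bundle of $P_\alpha Q$. So $f_\alpha^lw$ has order exactly $a_E(\la)-l$ along $E$, and is non-zero for all $l$.

Suppose instead that every $a_E(\la)$ is a non-negative integer. Then a power $w^\ell$ is a regular eigensection of $(\det N_{P_\alpha Q})^{\oo\ell}$. It is a highest weight vector in a rational representation of $P_\alpha$, so $f_\alpha^{\ell m+1}w^\ell=0$. Fix $x\in Q$, and pull back along the curve $\zeta\mapsto\exp(-\zeta f_\alpha)x$, trivializing the bundle by the group action. The section $w^\ell$ becomes a polynomial in $\zeta$ of degree at most $\ell m$. The multiplicities of its zeros are divisible by $\ell$, because $\operatorname{div}(w)$ is an integral divisor. So $w$ becomes a polynomial of degree at most $m$, and $(f_\alpha^{m+1}w)(x)=0$.
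\end{proof}

\begin{proof}[Proof of part \textup{(c)} of the main theorem]
By Proposition~\ref{prop:necessary}, only weights $\la\in\mc{P}$ can occur. For such a weight, Lemma~\ref{lem:finite} and Proposition~\ref{prop:rankone} show that $V_\la$ occurs exactly when (P3) holds.
\end{proof}

\section{Spaces of matrices, and a non-affine example}\label{sec:examples}

Many of the inequalities (P1) only express dominance. Suppose that $\Xi$ contains no simple root, and let $D$ be a divisor in (P1) that is not a wall. Then $D$ is moved by some $P_\alpha$. By Luna's description of such divisors \cite{Lun}, the order along $D$ of an eigensection of weight $\la$ of a linearized line bundle is $\langle\la,\alpha^\vee\rangle$ or $\frac12\langle\la,\alpha^\vee\rangle$. In view of \eqref{eq:colors}, $\mc{P}$ then consists of the dominant weights in $\Pi$ that satisfy the conditions given by the walls. This applies to the three spaces of matrices, for which we follow the conventions of \cite{Rai}.

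\subsection{Symmetric matrices}

Let $X=\Sym^2\C^n$, and let $Y_s$ be the orbit of matrices of rank $n-s$. The Schur complement gives the chart \eqref{eq:chart}, with $N=\Sym^2\C^s$. The character $\det N$ has weight $((s+1)^s,0^{n-s})$, and $\Xi=2\Z^n$. For $s\geq1$, the only wall $D_s\subset T^*_{Y_s}X$ is given by the determinant on $N^*$. It yields an arrow $Y_{s-1}\xrightarrow{D_s}Y_s$, and
\[a_{D_s}(\la)=\tfrac12(\la_s-s-1).\]

Take $O=Y_s$. Put $\varepsilon=0$ if $\mc{E}$ is trivial, and $\varepsilon=1$ otherwise. Then $\Pi$ is defined by the congruences $\la_i\equiv s+1$ for $i\leq s$ and $\la_i\equiv\varepsilon$ for $i>s$, modulo $2$. Omitting conditions whose indices are out of range, we find two cases.
\begin{itemize}
\item If $\varepsilon\equiv s$, then $\mc{S}=\{Y_s\}$. The walls impose $\la_s\geq s+1$ and $\la_{s+1}\leq s$.
\item If $\varepsilon\equiv s+1$, then $\mc{S}=\{Y_s,Y_{s+1}\}$. The walls impose $\la_s\geq s+1\geq\la_{s+2}$.
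\end{itemize}
These are the sets $\mc{C}^2(s,n)$ and $\mc{C}^1(s,n)$ of \cite{Rai}, and the characteristic varieties are those found in \cite{BG,Rai}. In both cases, \eqref{eq:h} gives the Hodge level
\[h(\la)=\tfrac12\sum_{i=1}^n\max(\la_i-s-1,\,0).\]
This includes the modules of the first case with $0<s<n$. They are the counterexamples of \cite{Rai} to Levasseur's conjecture, and they do not occur in the pole order filtrations of the determinant.

\subsection{General and skew-symmetric matrices}

Consider $m\times n$ matrices with $m\geq n$, and let $O=Y_s$ be the orbit of rank $n-s$. Here $N$ is the space of $(m-n+s)\times s$ matrices. The coset $\Pi$ consists of the pairs $(\la(s),\la)$ with $\la\in\Z^n$, where
\[\la(s)=(\la_1-m+n,\dots,\la_s-m+n,\,s^{m-n},\,\la_{s+1},\dots,\la_n).\]
If $m>n$ there are no walls. If $m=n$ there is one wall for each $s\geq1$, with $a_{D_s}=\la_s-s$. In both cases $\mc{S}=\{O\}$, and we obtain the dominant $\la$ with $\la_s\geq s+m-n$ and $\la_{s+1}\leq s$. The Hodge level is $h=\sum_{i\leq s}(\la_i-s-m+n)$.

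For $X=\bigwedge^2\C^n$, let $O=Y_s$ have corank $c$, where $c=2s$ or $c=2s+1$ according to the parity of $n$. Here $N=\bigwedge^2\C^c$. The weights in $\Pi$ have their first $2s$ entries equal in consecutive pairs, and likewise their last $n-c$ entries. If $n$ is odd, they also satisfy $\la_{2s+1}=2s$, and there are no walls. If $n$ is even, the Pfaffian gives walls with $a_{D_s}=\la_{2s}-2s+1$. They impose $\la_{2s}\geq2s-1$ and $\la_{2s+1}\leq2s$. Again $\mc{S}=\{O\}$, and $h=\sum_{i\leq s}(\la_{2i}-c+1)$. We have now recovered all the characters computed in \cite{Rai}.

\subsection{Failure of convexity}

Let $G=\operatorname{SL}_2\times(\C^*)^2$ act on the space $X$ of pairs of non-zero vectors in $\C^2$. Let $x,y$ be the linear eigenfunctions of the two vectors, and let $\Delta$ be their determinant. Take the closed orbit $O=\{\Delta=0\}$ and $M=\mc{O}_X[\Delta^{-1}]/\mc{O}_X$. We write $(i,j,k)$ for the weight of $x^iy^j\Delta^k$, so that the simple root is $\alpha=(1,1,-1)$. Then
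\[\Pi^+=\{k\leq-1\},\qquad\mc{P}=\{k\leq-1,\ i+j\geq0\}.\]
The orbit $Q$ is open in $X$, and the divisors $E$ are $x=0$ and $y=0$. The last coordinate of $\la^\alpha$ is $i+j+k+1$. By part (c) of the main theorem, the highest weights of $H^0(X,M)$ are the elements of $\mc{P}$ such that
\[i+j+k\geq-1\qquad\text{or}\qquad i,j\geq0.\]
The weights $(2,-2,-1)$ and $(0,0,-3)$ occur, but their midpoint $(1,-1,-2)\in\mc{P}$ does not. So (P3) cannot be omitted, and the convexity in Theorem~\ref{thm:basic} does not extend to all smooth spherical varieties.

\end{document}
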